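\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{corollary}[theorem]{\indent\sc Corollary}
\newtheorem{proposition}[theorem]{\indent\sc Proposition}
\newtheorem{claim}[theorem]{\indent\sc Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\indent\sc Definition}
\newtheorem{remark}[theorem]{\indent\sc Remark}
\numberwithin{equation}{section}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\vol}{\mathrm{vol}\,}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Sp}{\mathbf{S}}
\newcommand{\U}{\mathcal{U}}
\title{\uppercase{Ricci curvature and growth orders of harmonic functions}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
On a manifold with nonnegative Ricci curvature and Euclidean volume growth, we bound the sum of the first $k$ growth orders of harmonic functions from below by an average of the same sum over the asymptotic cones, and we prove a converse. As applications, we characterize the possible asymptotic behaviors of the growth orders, find the optimal constant in the Weyl type dimension bound, and construct in every dimension $n\ge3$ such a manifold on which all harmonic functions with polynomial growth are constant.
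\end{abstract}
\tableofcontents

\section{Introduction}
Let $(M,o)$ be a pointed complete $n$-dimensional Riemannian manifold $(n\ge3)$ with $\Ric_M\ge0$ and Euclidean volume growth:
\[v(M)=\lim_{R\to\infty}\frac{\vol B_R(o)}{\vol B_R(0_n)}>0.\]
Let $H^d(M)$ be the space of harmonic functions on $M$ which are $O(r^d)$ at infinity, where $r$ is the distance from $o$. The \textit{growth orders} of $M$ are
\[d_k(M)=\inf\{d\ge0;\ \dim H^d(M)\ge k+1\}\qquad(k\ge1,\ \inf\emptyset=\infty).\]
Every asymptotic cone of $M$ is a metric cone $C(X)$, and the cross sections $X$ form a compact space $\mathcal M_M$ in the Gromov--Hausdorff topology. If $0=\lambda_0(X)<\lambda_1(X)\le\cdots$ are the eigenvalues of $X$, then the growth orders of $C(X)$ are the numbers $\alpha_k(X)>0$ given by
\[\alpha_k(X)(\alpha_k(X)+n-2)=\lambda_k(X).\]
Honda's Liouville type theorem \cite[Theorem 1.4]{Ho} says that
\begin{equation}\label{honda}
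d_1(M)\ge\min_{X\in\mathcal M_M}\alpha_1(X).
\end{equation}
When $\mathcal M_M$ is a single point $X$, the works of Ding \cite{D2}, Xu \cite{Xu} and Huang \cite{Hu2} give $d_k(M)=\alpha_k(X)$ for all $k$.

Our aim is to find what replaces this equality when the asymptotic cone is not unique. We first need to record how often each cone is seen.

\begin{definition}[Scale measure]\label{scale}
Choose $X_i\in\mathcal M_M$ so that the pointed Gromov--Hausdorff distance between $(M,o,e^{-i}d_M)$ and $C(X_i)$, pointed at its pole, tends to $0$. A \textit{scale measure} of $M$ is a weak limit of a subsequence of the probability measures $N^{-1}\sum_{i=1}^N\delta_{X_i}$ on $\mathcal M_M$.
\end{definition}

\begin{theorem}[Comparison of growth orders]\label{A}
For every scale measure $\nu$ of $M$ and every $k\ge1$, we have
\[\sum_{j=1}^kd_j(M)\ge\int_{\mathcal M_M}\sum_{j=1}^k\alpha_j(X)\,d\nu(X).\]
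\end{theorem}

The case $k=1$ replaces the minimum in \eqref{honda} by an average. The general case also implies the dimension comparison theorem of \cite[\S5.4]{Ho}.

Our main result is a converse. For $0<v<1$, let $\Sp_v$ be the round $(n-1)$-sphere of volume $v\,\vol\Sp^{n-1}$, and put
\[\bar\alpha_j=\alpha_j(\Sp_v),\qquad N_v=\Big\lfloor\frac1{1-v}\Big\rfloor,\qquad J=\dim H^{N_v-1}(\R^n)-1.\]
Note that $J=0$ if $v<1/2$.

\begin{theorem}[Prescribed growth orders]\label{B}
Let $n\ge3$ and $0<v<1$. Let $\{d_j\}_{j\ge1}$ be a nondecreasing sequence in $(0,\infty]$ such that $d_j=\bar\alpha_j$ for $j\le J$ and
\begin{equation}\label{maj}
\sum_{j=1}^kd_j\ge\sum_{j=1}^k\bar\alpha_j\qquad\text{for every }k.
\end{equation}
Then there is a complete manifold $M=(\R^n,g)$ with the following properties:
\begin{enumerate}
\item $\Ric_M\ge0$, $v(M)=v$, and the curvature tensor is $O(r^{-2})$.
\item The only scale measure of $M$ is the Dirac measure at $\Sp_v$.
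\item $d_j(M)=d_j$ for every $j$.
\end{enumerate}
\end{theorem}

Thus, for $v<1/2$, condition \eqref{maj} is necessary and sufficient for a nondecreasing sequence to be the sequence of growth orders of a manifold satisfying 1 and 2. Taking $d_j=\infty$ for all $j$ gives the following.

\begin{corollary}\label{C}
For every $n\ge3$ and $0<v<1/2$, there is a complete metric on $\R^n$ with nonnegative Ricci curvature and asymptotic volume ratio $v$ for which every harmonic function with polynomial growth is constant.
\end{corollary}

This answers \cite[Question 1.3]{Xu} in the negative. Some upper bound on $v$ is needed here, and we do not know the best one; see Remark \ref{thr}. For the asymptotic behavior of the growth orders, the answer is complete for all $v$. (If $v(M)=1$, then $M$ is the Euclidean space.)

\begin{theorem}[Asymptotic behavior of growth orders]\label{D}
Let $n\ge3$, $0<v<1$, and let $\{d_j\}$ be a nondecreasing sequence of positive real numbers. There is a complete $n$-manifold $M$ with $\Ric_M\ge0$, $v(M)=v$ and $d_j(M)/d_j\to1$ if and only if
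\begin{equation}\label{asym}
\liminf_{k\to\infty}k^{-\frac n{n-1}}\sum_{j=1}^kd_j\ge\frac{n-1}n\left(\frac{(n-1)!}{2v}\right)^{\frac1{n-1}}.
\end{equation}
\end{theorem}

\begin{corollary}[Sharp Weyl type bounds]\label{E}
If $\Ric_M\ge0$ and $v(M)=v>0$, then
\begin{align*}
\limsup_{d\to\infty}\frac{\dim H^d(M)}{d^{n-1}}&\le\left(\frac n{n-1}\right)^{n-1}\frac{2v}{(n-1)!},\\
\liminf_{d\to\infty}\frac{\dim H^d(M)}{d^{n-1}}&\le\frac{2v}{(n-1)!}.
\end{align*}
For every $n\ge3$ and $0<v<1$, each inequality is an equality for some $M$.
\end{corollary}

Colding--Minicozzi \cite{CM1,CM2} proved that $H^d(M)$ is finite dimensional and bounded the upper limit by $C(n)v$. If the asymptotic cone is unique, then the limit exists and equals $2v/(n-1)!$ by Huang \cite{Hu2}. Yau asked whether $\dim H^d(M)\le\dim H^d(\R^n)$ for all integers $d$. This was recently disproved in \cite{O1} in some even dimension and in \cite{O2} in dimension three. The latter paper obtains $\dim H^d(M)\ge c(d+1)^2$ for $1<c<9v/4$ and large $d$, with a metric which may depend on $d$. Corollary \ref{E} shows that for a fixed three-manifold the factor $9v/4$ is the exact asymptotic bound. It also gives, for every $n\ge3$ and $(1-1/n)^{n-1}<v<1$, a single metric which violates Yau's inequality at infinitely many integers.

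The paper is arranged as follows.

In section $2$, we collect the known facts that we use.

In section $3$, we prove Theorem \ref{A}. The proof follows the growth of a Gram determinant. This method goes back to \cite{CM1} and Li \cite{Li}, and was used for sums of growth orders by Li--Wang \cite{LW} and Huang \cite{Hu1} in situations where the cone is unique.

In section $4$, we show that every spectral gap above the index $J$ can be closed by deforming $\Sp_v$, keeping the volume and the Ricci curvature bound.

In section $5$, we prove Theorem \ref{B}. We vary the cross section slowly, as in Perelman \cite{Pe} and Colding--Naber \cite{CN}. The idea of averaging growth rates by exchanging eigenfunctions of the cross section is from \cite{O1,O2}. Kalaj--Mitrovi\'c \cite{KM} move one harmonic function through infinitely many modes to make its frequency unbounded. Here we have to control all harmonic functions of one metric. We attach one real parameter to each exchange and determine all parameters by a single fixed point argument.

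In section $6$, we deduce Theorem \ref{D} and Corollary \ref{E}.

In section $7$, we prove a lemma on first variations of eigenvalues which is used in section $4$.

\section{Preliminaries}
Throughout the paper, we put $m=n-1$.

\subsection{Asymptotic cones}
Let $M$ be as in the introduction. We use the following facts.
\begin{enumerate}
\item[(F1)] Every sequence $(M,o,R_i^{-1}d_M)$ with $R_i\to\infty$ subconverges to a cone $(C(X),p)$, the volume measures converge to the Hausdorff measure $\mathcal H^n$, and $\mathcal H^m(X)=v(M)\,\vol\Sp^m$ \cite{CC0,CC1}.
\item[(F2)] $\mathcal M_M$ is compact, and each $\lambda_j$ is continuous on it \cite[\S5.2]{Ho}.
\item[(F3)] Under the convergence in (F1), harmonic functions on the unit balls with bounded $L^2$-norms subconverge locally uniformly to a harmonic function on $B_1(p)$. This combines the mean value inequality \cite{LS}, the gradient estimate \cite{CY}, and \cite{D1} or \cite[Theorem 1.3]{Ho}.
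\item[(F4)] A harmonic function on $B_1(p)$ vanishing at $p$ has a locally uniformly convergent expansion $\sum_{j\ge1}c_jr^{\alpha_j(X)}\phi_j$, where the $\phi_j$ are orthonormal eigenfunctions of $X$ \cite[Theorem 3.1]{Hu2}.
\item[(F5)] Weyl's law holds on each $X\in\mathcal M_M$ (\cite{AHT,ZZ}; see \cite[Proposition 2.1]{Hu2}). That is, $\alpha_j(X)\sim(j/c_v)^{1/m}$ as $j\to\infty$, where $c_v=2v(M)/m!$.
\end{enumerate}

\subsection{Metrics with a fixed volume form}\label{pert}
Let $h_0$ be the metric of $\Sp_v$ and $\omega$ its volume form. Unless stated otherwise, metrics on $\Sp^m$ are smooth and have volume form $\omega$. Their nonnegative Laplacians $L_h$ act in the same Hilbert space $L^2_0$ of functions with mean zero, whose norm we denote by $\|\cdot\|$. For a small symmetric tensor $\zeta$, let $[h+\zeta]$ be the metric conformal to $h+\zeta$ with volume form $\omega$.

We recall standard perturbation theory \cite{Ka}. In a smooth finite dimensional family of metrics, consider a group of consecutive eigenvalues which is separated from the others. The sum of their eigenspaces has, locally in the parameters, a smooth orthonormal basis. We call the matrix of the Laplacian in this basis the \textit{cluster matrix}. If $V$ is the eigenspace of $h$ for an eigenvalue $\lambda$, then the corresponding cluster matrix of $[h+\zeta]$ is $\lambda I+M_V(\zeta)+O(|\zeta|^2)$, where
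\[M_V(\zeta)(f,g)=-\int\mathring\zeta(\nabla f,\nabla g)\,\omega\qquad(f,g\in V)\]
and $\mathring\zeta$ is the trace-free part of $\zeta$. A bilinear form on $V$ is called \textit{scalar} if it is a multiple of the $L^2$ inner product.

We call $h$ \textit{$K$-simple} if $\lambda_1(h)<\cdots<\lambda_{K+1}(h)$. A \textit{$K$-frame} of $h$ is a linear isometry $\Phi$ from $\ell^2$ onto $L^2_0$ with $L_h\Phi e_j=\lambda_j(h)\Phi e_j$ for $j\le K$. Here $\{e_j\}_{j\ge1}$ is the standard basis.

Suppose that orthonormal eigenfunctions $\phi_1,\dots,\phi_K$ vary smoothly along a path of metrics. Then a frame with $\Phi e_j=\phi_j$ can be transported along the path, smoothly in operator norm and smoothly in any additional parameters. Indeed, we solve $\dot\Phi=B\Phi$, where $B$ is the skew-adjoint operator of finite rank given by $B\phi_j=\dot\phi_j$ and $Bf=-\sum_j\langle f,\dot\phi_j\rangle\phi_j$ for $f\perp\phi_1,\dots,\phi_K$.

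\section{A comparison theorem for growth orders}
\begin{proof}[Proof of Theorem \ref{A}]
We may assume $d_k(M)<\infty$. Fix $\epsilon>0$ and take linearly independent $u_j\in H^{d_j(M)+\epsilon}(M)$ $(1\le j\le k)$ with $u_j(o)=0$. By unique continuation, the matrix
\[G(r)=\Big(r^{-n}\int_{B_r(o)}u_ju_l\,d\mathrm{vol}\Big)_{j,l}\]
is positive definite. Let $X_i$ be as in Definition \ref{scale}.

\begin{claim}\label{det}
We have
\[\limsup_{i\to\infty}\frac{\det G(e^{i-1})}{\det G(e^i)}\exp\Big(2\sum_{j=1}^k\alpha_j(X_i)\Big)\le1.\]
\end{claim}

Take a subsequence realizing the upper limit along which $X_i\to X$. The ratio of the determinants does not depend on the basis of $\mathrm{span}\{u_j\}$. For each $i$ we use a basis which is orthonormal in $L^2$ of the unit ball of $(M,o,e^{-i}d_M)$. By (F1) and (F3), these bases subconverge to harmonic functions $w_1,\dots,w_k$ on $B_1(p)\subset C(X)$ which vanish at $p$. Their Gram matrix on $B_1(p)$ is at most $I$, and the ratio converges to the determinant of
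\[G_\infty=\Big(e^n\int_{B_{1/e}(p)}w_jw_l\,d\mathcal H^n\Big)_{j,l}.\]
Expand the $w_j$ in the functions $r^{\alpha_l(X)}\phi_l$, normalized in $L^2(B_1(p))$. This gives $G_\infty=Z^*\mathrm{diag}(e^{-2\alpha_l(X)})_{l\ge1}Z$ with a linear map $Z:\R^k\to\ell^2$ of norm at most $1$. By the min-max principle, the $j$-th largest eigenvalue of $G_\infty$ is at most $e^{-2\alpha_j(X)}$. Together with (F2), this proves Claim \ref{det}.

Summing the logarithms and using Hadamard's inequality, we get
\[2\sum_{i=1}^N\sum_{j=1}^k\alpha_j(X_i)-o(N)\le\log\det G(e^N)\le2N\sum_{j=1}^k(d_j(M)+\epsilon)+O(1).\]
We divide by $2N$, pass to the subsequence which defines $\nu$ using (F2), and let $\epsilon\to0$.
\end{proof}

\section{Crossings of eigenvalues on spheres}
In this section and the next, we fix $n\ge3$ and $0<v<1$. The main result of this section is Proposition \ref{family}.

\subsection{Closing the spectral gaps}
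For $\kappa>0$ small, consider the metrics $h$ with
\[\Ric_h>(n-2+2\kappa)h,\qquad h>\kappa h_0,\qquad|h|_{C^2(h_0)}<\kappa^{-1}.\]
Let $\U$ be the set of those which can be joined to $h_0$ by a smooth path of such metrics. It is open in the $C^2$-topology.

\begin{lemma}\label{close}
If $\kappa$ is small enough, then for every $a>J$ there is $h\in\U$ with $\lambda_a(h)=\lambda_{a+1}(h)$.
\end{lemma}
\begin{proof}
Put $k_N=\dim H^N(\R^n)-1$. We can take $h=h_0$ unless $a=k_N$ with $N\ge N_v$. Fix $s_0$ with $1+1/N_v<s_0<1/v$; this is possible since $N_v+1>1/(1-v)$.

Write the points of $\Sp^m$ as $(\sqrt{1-x^2}\,e^{\sqrt{-1}\theta},x\xi)$ with $0\le x\le1$ and $\xi\in\Sp^{m-2}$. For a large integer $q$ and $1\le s\le s_0$, put $\tau=(s-1)/(q-1)$ and
\[F=1-(1-\tau)x^2-\tau x^{2q},\qquad\tilde h_s=\frac{dx^2}F+x^2g_{\Sp^{m-2}}+\frac F{s^2}d\theta^2.\]
Since $F$ is even, $F(0)=1$, $F(1)=0$ and $F'(1)=-2s$, this is a smooth family of metrics on $\Sp^m$. The metric $\tilde h_1$ is the unit sphere, and the volume form of $\tilde h_s$ is $s^{-1}$ times that of $\tilde h_1$. The eigenvalues of the curvature operator are among $-F''/2$, $-F'/(2x)$ and $(1-F)/x^2$, which are all at least $1-\tau$. Hence $(vs)^{2/m}\tilde h_s$ is a path from $h_0$ with volume form $\omega$, and with sectional curvature greater than $1$ if $q$ is large. It suffices to show that two such paths close all the gaps in question, since both lie in $\U$ for small $\kappa$.

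Suppose that $\lambda_{k_N}<\lambda_{k_N+1}$ along the whole path. Let $V_s$ be the sum of the eigenspaces of $\tilde h_s$ for $\lambda_0,\dots,\lambda_{k_N}$. It varies continuously, so its isomorphism class as a representation of the rotations in $\theta$ is constant.

First, $V_{s_0}$ contains a function $f\ne0$ with $f_{\theta\theta}=-N^2f$. It vanishes at $x=1$. Put $s=s_0$, $\beta=Ns_0$ and $\beta'=\beta\sqrt{1-\tau}$. From $1/F\ge1+(1-\tau)x^2/F$ we get
\[Ff_x^2+\beta^2f^2/F\ge\beta^2f^2-2\beta'xff_x.\]
Integration against the volume form, whose density is a multiple of $x^{m-2}$, gives
\begin{equation}\label{low}
\lambda_{k_N}(\tilde h_{s_0})\ge\beta^2+(m-1)\beta'.
\end{equation}
For a fixed $q$, Weyl's law gives $\lambda_{k_N}(\tilde h_{s_0})\sim N^2s_0^{2/m}$. Since $m\ge2$, this contradicts \eqref{low} for large $N$. So one path closes all but finitely many of the gaps.

Next, let $W$ be the space of restrictions to $\Sp^m$ of rotation invariant polynomials of degree at most $N+1$. Its dimension exceeds that of the invariant part of $V_1$. Hence some nonzero element of $W$ is orthogonal to $V_{s_0}$. As $q\to\infty$, we have $F\to1-x^2$ uniformly, and so
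\[\lambda_{k_N+1}(\tilde h_{s_0})\le(N+1)(N+m)+o(1).\]
Since $\beta>N+1$, this contradicts \eqref{low} for large $q$. So a second path closes the remaining gaps.
\end{proof}

From now on we fix such a $\kappa$.

\subsection{Isolated double eigenvalues}
The following lemma is proved in section $7$.

\begin{lemma}\label{var}
Let $V$ be an eigenspace of $h$ with positive eigenvalue.
\begin{enumerate}
\item For every $x\in\Sp^m$, the form $(f,g)\mapsto f(x)g(x)$ on $V$ differs from some $M_V(\zeta)$ by a scalar form.
\item For every plane $V_0\subset V$, the trace-free parts of the forms $M_V(\zeta)|_{V_0}$ exhaust the trace-free symmetric forms on $V_0$.
\item If $\dim V=2$ and $V'$ is another eigenspace with $\dim V'\ge2$, then there is $\zeta$ such that $M_V(\zeta)$ is scalar and $M_{V'}(\zeta)$ is not.
\end{enumerate}
\end{lemma}

The next lemma is a form of the well known principle that multiple eigenvalues have codimension two; see \cite{Te}.

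\begin{lemma}\label{conn}
The $K$-simple metrics are dense in $\U$. Any two of them are joined by a smooth path of $K$-simple metrics in $\U$.
\end{lemma}
\begin{proof}
Let $h_\tau$ $(0\le\tau\le1)$ be a smooth path in $\U$. Consider the pairs $(\tau,V_0)$ where $V_0$ is a plane in the eigenspace of some $\lambda_j(h_\tau)$ with $j\le K$. They form a compact set, and surjectivity is an open condition. Hence there is a finite dimensional space $Z$ of tensors such that the variations in $Z$ already give the surjectivity in Lemma \ref{var}(2), for all such planes of all the metrics $[h_\tau+\zeta]$ with $\zeta\in Z$ small.

Let $I$ be an interval of at least two indices which meets $\{1,\dots,K\}$. Let $B_I$ be the set of $(\tau,\zeta)$ for which $I$ is exactly the index set of one eigenvalue. Near a point of $B_I$, the cluster matrix $Y$ of $I$ is defined, and $B_I\subset\{Y_{11}=Y_{22},\,Y_{12}=0\}$. The latter is a submanifold of codimension two. Therefore the projection of $\bigcup_IB_I$ to $Z$ has measure zero, and the path $[h_\tau+\zeta]$ is $K$-simple for almost every small $\zeta$. Since $K$-simplicity is an open condition, both assertions follow.
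\end{proof}

\begin{lemma}\label{double}
For $J<a<K$, there is $h_*\in\U$ such that $\lambda_a(h_*)=\lambda_{a+1}(h_*)$ and $\lambda_j(h_*)<\lambda_{j+1}(h_*)$ for all other $j\le K$.
\end{lemma}
\begin{proof}
Let $h\in\U$ satisfy $\lambda_a=\lambda_{a+1}=\lambda$, with eigenspace $V$.

\begin{claim}\label{ift}
Suppose that $M_V(\zeta_0)$ has an eigenvalue of multiplicity exactly two, in the positions corresponding to $a$ and $a+1$. Then for small $\delta>0$ there are metrics $[h+\delta\zeta_0+O(\delta^2)]$ with $\lambda_{a-1}<\lambda_a=\lambda_{a+1}<\lambda_{a+2}$.
\end{claim}

Let $V_0$ be the eigenplane of $M_V(\zeta_0)$ in question. By Lemma \ref{var}(2), choose $\zeta_1,\zeta_2$ which give a basis of the trace-free forms on $V_0$. The cluster matrix of $[h+\delta(\zeta_0+z_1\zeta_1+z_2\zeta_2)]$ is $\lambda I+\delta Y(\delta,z)$, where $Y$ is smooth and $Y(0,z)=M_V(\zeta_0+z_1\zeta_1+z_2\zeta_2)$. Restrict $Y(\delta,z)$ to its spectral plane near $V_0$ and take the trace-free part. This vanishes at $(0,0)$ and has invertible derivative in $z$ there. The implicit function theorem gives zeros $z(\delta)=O(\delta)$, which proves Claim \ref{ift}.

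Start with $h$ from Lemma \ref{close}. Choose $\dim V-2$ points $x_l$ whose evaluation functionals on $V$ are independent. The form $\sum_l\pm f(x_l)g(x_l)$ has a two dimensional kernel, and the signs prescribe its number of negative eigenvalues. By Lemma \ref{var}(1) and Claim \ref{ift}, we may therefore assume $\dim V=2$.

Fix $K'\ge K$ with $\lambda_{K'}<\lambda_{K'+1}$. If there is another multiple eigenvalue among $\lambda_1,\dots,\lambda_{K'}$, apply Claim \ref{ift} with $\zeta_0$ from Lemma \ref{var}(3). For small $\delta$, this opens a new gap among these eigenvalues and keeps the old ones open. After finitely many steps we obtain $h_*$.
\end{proof}

Given $a$, let $R_\theta$ be the rotation of $\ell^2$ in the plane of $e_a,e_{a+1}$ with $R_\theta e_a=\cos\theta\,e_a+\sin\theta\,e_{a+1}$.

\begin{proposition}[Crossing families]\label{family}
Let $J<a<K$, let $h\in\U$ be $K$-simple and let $\Phi$ be a $K$-frame of $h$. There are $c>0$ and a smooth family of metrics $h(\delta,\theta)\in\U$ with $K$-frames $\Phi(\delta,\theta)$, for $(\delta,\theta)\in[0,1]\times[0,\pi]$, with the following properties:
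\begin{enumerate}
\item $h(0,\theta)$ does not depend on $\theta$, and $\Phi(0,\theta)=\Phi(0,0)R_\theta$.
\item $\lambda_{j+1}-\lambda_j\ge c\delta$ at $h(\delta,\theta)$ for all $j\le K$.
\item $(h,\Phi)$ is joined to $(h(1,0),\Phi(1,0))$ by a smooth path of $K$-simple metrics in $\U$ with $K$-frames.
\end{enumerate}
\end{proposition}
\begin{proof}
Take $h_*$ from Lemma \ref{double} and an orthonormal basis $\phi,\psi$ of its double eigenspace $V$. Choose $\zeta_1,\zeta_2$ so that the trace-free parts of $M_V(\zeta_1)$ and $M_V(\zeta_2)$ are $\left(\begin{smallmatrix}-1&0\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}0&-1\\-1&0\end{smallmatrix}\right)$. For small $\epsilon>0$, put
\[h(\delta,\theta)=[h_*+\epsilon\delta(\cos2\theta\,\zeta_1+\sin2\theta\,\zeta_2)].\]
The cluster matrix is $\lambda_a(h_*)I+\epsilon\delta Y(\epsilon\delta,\theta)$ with $Y$ smooth. The two eigenvalues of $Y(0,\theta)$ differ by $2$, and the lower eigenvector is $\cos\theta\,\phi+\sin\theta\,\psi$. Hence 2 holds, and the first $K$ eigenlines extend smoothly to $\delta=0$.

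Join $h$ to $h(1,0)$ by Lemma \ref{conn}. Transport $\Phi$ along this path and then along $\theta=0$ down to $\delta=0$. The resulting frame $\Phi(0,0)$ sends $e_a,e_{a+1}$ to $\pm\phi,\pm\psi$. Replacing $(\psi,\zeta_2)$ by $(-\psi,-\zeta_2)$ if necessary, we may assume that the signs agree. Put $\Phi(0,\theta)=\Phi(0,0)R_\theta$ and transport these frames in the $\delta$-direction.
\end{proof}

\section{Manifolds with prescribed growth orders}
In this section, we prove Theorem \ref{B}. The mechanism is as follows. A harmonic function can follow an eigenfunction of a slowly moving cross section. In a crossing family with $\delta$ small, a quick turn of $\theta$ by about $\pi/2$ hardly changes the metric, so it hardly changes the harmonic functions, but it exchanges the $a$-th and $(a+1)$-th eigenlines. We use such turns to give each harmonic function a prescribed average growth rate.

\subsection{Slowly varying cones}
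Let $h_t$ $(t\in\R)$ be a smooth path in $\U$ with $h_t=h_0$ for $t\le0$. Let $b\ge1$ be a smooth nonincreasing function with $b=v^{-1/m}$ for $t\le-1$. Put
\begin{equation}\label{metric}
g=e^{2\varphi(t)}(dt^2+h_t),\qquad\varphi(t)=\int_0^tb,\qquad r(t)=\int_{-\infty}^te^{\varphi}.
\end{equation}
The part $t\le-1$ is a punctured Euclidean ball. Adding its center $o$, we get a complete metric on $\R^n$, and $r$ is the distance from $o$. Since $\mathrm{tr}_h\dot h=0$, the Gauss--Codazzi equations and the formula for a conformal change give
\begin{equation}\label{ric}
\begin{split}
\Ric(\partial_t,\partial_t)&=-m\dot b-\tfrac14|\dot h|^2,\qquad\Ric(\partial_t,\cdot)|_{T\Sp^m}=\tfrac12\mathrm{div}_h\dot h,\\
\Ric|_{T\Sp^m}&=\Ric_h-\big((n-2)b^2+\dot b\big)h-\tfrac12\ddot h+\tfrac12\dot hh^{-1}\dot h-\tfrac{n-2}2b\dot h.
\end{split}
\end{equation}

We write $u(t)$ for the restriction of a function $u$ to $\{t\}\times\Sp^m$, and $L_t=L_{h_t}$. Harmonic functions satisfy
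\[\ddot u+(n-2)b\dot u=L_tu.\]
Integrating this against $e^{(n-2)\varphi}$ and against $e^{(n-2)\varphi}u$, we see that the mean of $u(t)$ equals $u(o)$ and that $\|u(t)\|$ is nondecreasing.

Let $P_t:L^2_0\to L^2_0$ send $f$ to $u(t-1)$, where $u$ is harmonic on $B_{r(t)}(o)$ with boundary values $f$. Let $A_t$ be the positive operator with $A_t(A_t+n-2)=L_t$. By Lichnerowicz's estimate, $A_t\ge1$.

\begin{lemma}\label{poisson}
There is $C=C(n,v,\kappa)$ such that for every $T$,
\[\|P_T-e^{-A_T}\|\le C\Theta,\qquad\Theta=\sup_{t\le T}e^{-(T-t)/4}\big(|\dot h_t|_{C^0}+b(t)-1\big).\]
\end{lemma}
\begin{proof}
Let $f\in L_0^2$ be smooth with $\|f\|=1$, and let $u$ be its harmonic extension. For $t\le T$, put $\tau=T-t$ and
\[u_0(t)=e^{-\tau A_T}f,\qquad w=u-u_0,\qquad\varrho=e^{(n-2)(\varphi(t)-\varphi(T))}\le e^{-\tau}.\]
Then $\ddot u_0+(n-2)\dot u_0=L_Tu_0$ and $w(T)=0$. Integration by parts gives
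\begin{align*}
\mathcal E^2&:=\int_{-\infty}^T\varrho\,\big(\|\dot w\|^2+\|L_t^{1/2}w\|^2\big)dt\\
&=\int_{-\infty}^T\varrho\,\big(\langle(L_T-L_t)u_0,w\rangle+(n-2)(b-1)\langle\dot u_0,w\rangle\big)dt.
\end{align*}
By the spectral theorem, $\|\dot u_0\|+\|L_T^{1/2}u_0\|\le C\tau^{-1}e^{-\tau/2}$. Moreover, $|h_T-h_t|_{C^0}\le\tau e^{\tau/4}\Theta$ and $b-1\le e^{\tau/4}\Theta$. The metrics in $\U$ are uniformly equivalent, so
\[\mathcal E^2\le C\Theta\int_{-\infty}^T\varrho\,e^{-\tau/4}\big(\|L_t^{1/2}w\|+\tau^{-1}\|w\|\big)dt.\]
We have $\|w\|\le\|L_t^{1/2}w\|$ for all $\tau$, and $\|w\|\le C\tau^{1/2}\mathcal E$ for $\tau\le1$. Hence $\mathcal E^2\le C\Theta\mathcal E$, and $\|w(T-1)\|\le C\mathcal E\le C\Theta$.
\end{proof}

\subsection{Construction of the metrics}
Fix $\{d_j\}$ as in Theorem \ref{B}, and put $K_l=J+l+1$ for $l\ge1$.

\begin{lemma}\label{word}
There are real numbers $c_l\to\infty$ such that the following holds with $d_j^l=\min\{d_j,c_l\}$. For each $l$ there is a sequence $\pi_0,\dots,\pi_{q_l}$ of permutations of $\{1,\dots,K_l\}$ such that $\pi_0=\pi_{q_l}=\mathrm{id}$, each $\pi_s$ is either $\pi_{s-1}$ or $(a\ \ a+1)\circ\pi_{s-1}$ with $J<a<K_l$, and
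\[\Big|\frac1{q_l}\sum_{s=1}^{q_l}\bar\alpha_{\pi_s(j)}-d_j^l\Big|\le\frac1l\qquad(j\le K_l).\]
\end{lemma}
\begin{proof}
By \eqref{maj}, we can choose $c_l$ with $\sum_{J<j\le K_l}(d_j^l-\bar\alpha_j)=0$. It is at least the mean of $\bar\alpha_{J+1},\dots,\bar\alpha_{K_l}$. So $c_l\to\infty$, and $d_j^l=\bar\alpha_j$ for $j\le J$. The partial sums $\sum_{J<j\le k}(d_j^l-\bar\alpha_j)$ are nonnegative as long as $d_k\le c_l$. From there on they are concave in $k$, and they end at $0$. Hence they are all nonnegative.

By the theorems of Hardy--Littlewood--P\'olya and Birkhoff on majorization, $(d_j^l)_{J<j\le K_l}$ is a convex combination of rearrangements of $(\bar\alpha_j)_{J<j\le K_l}$. Take a closed walk by adjacent transpositions through all permutations of $\{J+1,\dots,K_l\}$. Pause at each permutation for a large number of steps, nearly proportional to its weight.
\end{proof}

Choose $K_l$-simple metrics $h^l\in\U$ with $|h^l-h_0|_{C^2}\le1/l$ and $|\alpha_j(h^l)-\bar\alpha_j|\le1/l$ for $j\le K_l$. Choose $K_l$-frames $\Phi^l$ and smooth paths of $K_l$-simple metrics in $\U$ with $K_l$-frames from $(h^l,\Phi^l)$ to $(h^{l+1},\Phi^{l+1})$. This is done inductively by Lemma \ref{conn} and transport, followed by a plane rotation which moves the $K_{l+1}$-th vector to an eigenfunction. For each $J<a<K_l$, fix a crossing family for $(h^l,\Phi^l)$ by Proposition \ref{family}. Also fix a path in $\U$ from $h_0$ to $h^1$, which we count among the data for $l=1$.

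For each $l$ these are finitely many compact families. So one number $\Lambda_l$ bounds all of the following:
\begin{itemize}
\item $K_l$, $q_l$, and $\exp\alpha_{K_l+1}$ on these families;
\item the constants $1/c$ of the crossing families, and the numbers $(\lambda_{j+1}-\lambda_j)^{-1}$, $j\le K_l$, on the $K_l$-simple paths;
\item the $C^3$-norms of the metrics in all variables, and the first derivatives of the frames.
\end{itemize}

We divide the half line $t>0$ into \textit{stages} $(T_{i-1},T_i]$, $i\ge i_0$, where $T_{i_0-1}=0$ and $T_i=T_{i-1}+i^{17}$. Put $t_i=T_{i-1}+2i^{16}+1$. In stage $i$, to run through a path \textit{slowly} means to do so in time $i^{16}$. Every path is parametrized by a rescaling of one fixed smooth step function which is constant near its ends. The prescribed motions start at the beginning of the stage and follow each other without pause. For the rest of the stage, $(h_t,\Phi_t)$ is constant.

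In stage $i_0$, we go slowly from $h_0$ to $h^1$. The later stages are grouped into \textit{epochs} $(S_l,S_{l+1}]$, $l\ge1$, with $S_1=T_{i_0}$. Epoch $l$ starts at $(h^l,\Phi^l)$. It consists of a number of repetitions of the sequence in Lemma \ref{word}, with one stage for each $s=1,\dots,q_l$, and of a last stage in which we go slowly to $(h^{l+1},\Phi^{l+1})$.

If $\pi_s=\pi_{s-1}$, nothing moves in the corresponding stage $i$. If $\pi_s=(a\ \ a+1)\circ\pi_{s-1}$, we take a parameter
\[\vartheta_i\in[-i^{-3},i^{-3}],\]
put $\delta=i^{-8}$, and move in the crossing family for $a$ as follows:
\begin{enumerate}
\item Go slowly from $(h^l,\Phi^l)$ to the parameter $(1,0)$, and slowly on to $(\delta,0)$.
\item Turn from $(\delta,0)$ to $(\delta,\pi/2+\vartheta_i)$ during the unit interval $[t_i-1,t_i]$.
\item Return slowly to $(\delta,0)$, slowly to $(1,0)$, and slowly to $(h^l,\Phi^l)$.
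\end{enumerate}
In this case we call $t_i$ a \textit{turning time}.

We choose the numbers of repetitions so large that $S_{l+1}\ge(l+1)S_l$, and that $\Lambda_l\le\log i$ whenever stage $i$ uses the data for $l$. In stage $i$, we write $A\lesssim B$ if $A\le C(\log i)^CB$ with $C$ independent of $i$, $i_0$ and $\vartheta=\{\vartheta_i\}$. We take $i_0$ so large that each of the finitely many factors $C(\log i)^C$ occurring below is less than $i^{1/2}$ for $i\ge i_0$.

By Proposition \ref{family}(1), the $\theta$-derivatives of $h(\delta,\theta)$ are $\lesssim\delta$. Hence there is a smooth function $\sigma$ on $[0,\infty)$, independent of $\vartheta$, such that $|\dot h_t|_{C^1}+|\ddot h_t|_{C^0}\le\sigma(t)$ and, in stage $i$,
\[\sigma\lesssim i^{-8}\ \text{ on }[t_i-2,t_i+1],\qquad\sigma\lesssim i^{-16}\ \text{ elsewhere}.\]
For $t\ge0$, put $b(t)=1+C_1\int_t^\infty\sigma^2$, where $C_1=C_1(n,v,\kappa)$ is large. Then
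\begin{equation}\label{b}
b-1\lesssim i^{-14}\qquad\text{in stage }i.
\end{equation}
In particular $b(0)<v^{-1/m}$, so $b$ extends to $\R$ as required in \eqref{metric}.

\begin{proposition}\label{geom}
For every $\vartheta$, the metric \eqref{metric} satisfies 1 and 2 of Theorem \ref{B}.
\end{proposition}
\begin{proof}
For $t\le0$, we have $\Ric\ge0$ by \eqref{ric}, because $\Ric_{h_0}=(n-2)v^{-2/m}h_0$ and $\dot b\le0$. For $t\ge0$, both $\sigma$ and $b-1$ are small. So \eqref{ric} gives
\[\Ric(\partial_t,\partial_t)\ge(mC_1-C)\sigma^2,\quad\big|\Ric(\partial_t,\cdot)|_{T\Sp^m}\big|\le C\sigma,\quad\Ric|_{T\Sp^m}\ge\kappa h_t\]
with $C=C(n,v,\kappa)$. Thus $\Ric\ge0$ if $(mC_1-C)\kappa\ge C^2$.

Since $b\to1$, we have $e^\varphi/r\to1$, that is, $d\log r/dt\to1$. The sphere of radius $r$ has area $e^{m\varphi}v\,\vol\Sp^m$, so $v(M)=v$. The curvature is $O(e^{-2\varphi})$, because $\U$ is bounded in $C^2$. Finally, as $t\to\infty$, the pointed distance between $(M,o,r(t)^{-1}d_M)$ and the cone over $h_t$ tends to $0$, and $h_t\to h_0$ outside a union of intervals of density zero. This gives 2.
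\end{proof}

\subsection{Harmonic functions which follow eigenfunctions}
From now on, $t\ge S_1$ is an integer. For $t$ in stage $i$ of epoch $l$, put
\[Q_t=\Phi_{t-1}^{-1}P_t\Phi_t,\qquad D_t=\Phi_t^{-1}e^{-A_t}\Phi_t,\qquad\mu_j=e^{-\alpha_j(h_t)},\]
\[\gamma_t=i^{-9},\qquad\varepsilon_t=i^{-13}+i^{-5}e^{-|t-t_i|/4}.\]
We have $D_te_j=\mu_je_j$ for $j\le K_l$, and $D_t$ has norm $\mu_{K_l+1}$ on the orthogonal complement of these vectors. By Proposition \ref{family}(2) and the choice of $\Lambda_l$,
\begin{equation}\label{gap}
\mu_{j+1}\le(1-\gamma_t)\mu_j\quad(j\le K_l),\qquad\mu_{K_l+1}^{-1}\lesssim1.
\end{equation}

If $t=t_i$ is a turning time, put $W_t=R_{\pi/2}$ and $O_t=R_{\vartheta_i}$. Otherwise put $W_t=O_t=I$. The norm of $\Phi_{t-1}^{-1}\Phi_t-W_tO_t$ is $\lesssim i^{-8}$ in the first case and $\lesssim i^{-16}$ in the second. Lemma \ref{poisson} and \eqref{b} now give
\begin{equation}\label{Q}
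Q_t=W_t(O_tD_t+E_t),\qquad\|E_t\|\lesssim i^{-14}+i^{-8}e^{-|t-t_i|/4}\le\varepsilon_t/i.
\end{equation}
Each of these operators depends on finitely many $\vartheta_i$. The dependence is continuous in operator norm, since Poisson kernels at interior points and resolvents depend continuously on the metric.

Define $\eta_t^-$ and $\eta_t^+$ by
\begin{equation}\label{eta}
\begin{split}
\eta_t^-&=(1-\gamma_t)\eta_{t-1}^-+\varepsilon_t,\qquad\eta^-_{S_1}=0,\\
\eta_{t-1}^+&=(1-\gamma_t)\eta_t^++\varepsilon_t+2i^{-3}1_{\{t=t_i\}},
\end{split}
\end{equation}
taking the smallest nonnegative solution of the second recursion. The terms $\varepsilon_t$ of stage $i$ contribute at most $i^{-13}/i^{-9}+Ci^{-5}$ to either sequence. Passing through $i^{16}$ steps of stage $i$ reduces any contribution by the factor $e^{-i^7}$. Therefore
\begin{equation}\label{etab}
\eta_t^-\le Ci^{-4},\quad\eta_t^+\le Ci^{-3}\quad(T_{i-1}\le t\le T_i),\qquad\eta^+_{t_i}\le Ci^{-4}.
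\end{equation}

For $j\ge1$, let $S(j)=S_l$, where $l$ is the first index with $j\le K_l$. We define the \textit{position} $p_j(t)$ for $t\ge S(j)$ as follows. It starts at $j$, and it changes only at turning times, where $p_j(t)=(a\ \ a+1)p_j(t-1)$. In epoch $l$, the map $j\mapsto p_j(t)$ is a permutation of $\{1,\dots,K_l\}$. Also $W_te_{p_j(t)}=\pm e_{p_j(t-1)}$.

\begin{proposition}\label{shadow}
There are parameters $\vartheta$ and harmonic functions $u_j$ $(j\ge1)$ on $M$ with $u_j(o)=0$ such that, for all integers $t\ge S(j)$,
\[u_j(t)=c_t^j\,\Phi_tx_t^j,\qquad|x_t^j-e_{p_j(t)}|\le\eta_t^-+\eta_t^+,\]
where the numbers $c_t^j\ne0$ satisfy
\[\big|\log|c_t^j/c_{t-1}^j|-\alpha_{p_j(t)}(h_t)\big|\le\varepsilon_t\qquad(t>S(j)).\]
\end{proposition}
\begin{proof}
We look for $x_t^j=e_{p_j(t)}+y_t^j+z_t^j$, where $y_t^j$ involves only the coordinates below $p_j(t)$, $z_t^j$ involves only those above, and
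\[|y_t^j|\le\eta_t^-,\qquad|z_t^j|\le\eta_t^+,\qquad y^j_{S(j)}=0.\]
Let $\mathcal K$ be the set of all such collections $(\vartheta,y,z)$. With the product of the weak topologies, it is compact and convex. We define a map $\mathcal K\to\mathcal K$ of Lyapunov--Perron type. The pair $(j,t)$ with $t>S(j)$ will produce new values of $y_t^j$ and $z_{t-1}^j$.

Fix $(j,t)$ and omit the index $t$ on the operators. Put $p=p_j(t)$, $x=x_t^j$ and $\tilde x=\pm W^{-1}x_{t-1}^j$, with the sign chosen so that the $p$-th coordinate $\tilde x(p)$ is $1$. We want to solve
\begin{equation}\label{eq}
(OD+E)x=\rho\,\tilde x,\qquad\text{where }\rho=\langle(OD+E)x,e_p\rangle.
\end{equation}
Put $I=\{a,a+1\}$ if $t$ is a turning time and $p\in\{a,a+1\}$. Put $I=\{p\}$ otherwise. We have
\begin{equation}\label{rho}
|\rho-\mu_p|\lesssim\varepsilon_t/i.
\end{equation}
This follows from \eqref{Q} if $I=\{p\}$. In the other case the rotation adds an error $O(i^{-6})$, while $\varepsilon_t\ge i^{-5}$.

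Let $\Pi^-$ and $\Pi^+$ be the projections to the coordinates below and above $I$. They commute with $O$, $D$ and $W$. The corresponding parts of \eqref{eq} are
\[\Pi^-x=(OD)^{-1}\Pi^-(\rho\tilde x-Ex),\qquad\Pi^+\tilde x=\rho^{-1}\Pi^+(OD+E)x,\]
where the inverse is taken on the range of $\Pi^-$. We use the right hand sides as the new values of the left hand sides. By \eqref{gap}, \eqref{Q} and \eqref{rho}, their norms are at most
\[(1-\gamma_t)\eta_{t-1}^-+\varepsilon_t\qquad\text{and}\qquad(1-\gamma_t)\eta_t^++\varepsilon_t,\]
respectively. If $I=\{p\}$, this defines new $y_t^j$ and $z_{t-1}^j$, which satisfy the required bounds by \eqref{eta}.

If $I=\{p,p'\}$, then $t=t_i$ and one coordinate of \eqref{eq} remains:
\begin{equation}\label{last}
\pm\mu_p\sin\vartheta_i+\mu_{p'}x(p')\cos\vartheta_i+(Ex)(p')=\rho\,\tilde x(p').
\end{equation}

\textit{Case 1: $p=a+1$, so the position has gone up.} Then $x(p')$ is a coordinate of $y_t^j$, and $\pm\tilde x(p')$ is a coordinate of $z_{t-1}^j$. Neither has received a new value yet. We give the first the value $0$, and define the second by dividing the left hand side of \eqref{last} by $\rho$. By \eqref{etab} and \eqref{rho}, the result has absolute value at most $2i^{-3}$. This is allowed by the last term in \eqref{eta}.

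\textit{Case 2: $p=a$, so the position has gone down.} Then the new $y_t^j$ and $z_{t-1}^j$ are already defined. We use \eqref{last} to define the new $\vartheta_i$, namely
\[\arcsin\Big(\mu_p^{-1}\big(\rho\,\tilde x(p')-\mu_{p'}x(p')\cos\vartheta_i-(Ex)(p')\big)\Big).\]
Here $|x(p')|\le\eta_{t_i}^+$ and $|\tilde x(p')|\le\eta^-_{t_i-1}$. By \eqref{etab}, the new value is $\lesssim i^{-4}$ in absolute value, so it lies in $[-i^{-3},i^{-3}]$.

At each turning time, Case 2 occurs for exactly one $j$. So we have defined a map $\mathcal K\to\mathcal K$. Each new coordinate depends on finitely many old ones, through bounded operators which are norm continuous in $\vartheta$ and through weakly continuous scalars. Hence the map is continuous, and the Schauder--Tychonoff theorem gives a fixed point.

At the fixed point, \eqref{eq} holds for all $(j,t)$, that is, $Q_tx_t^j=\pm\rho\,x_{t-1}^j$. Put $c^j_{S(j)}=1$ and $c_t^j=\pm c^j_{t-1}/\rho$. Then $f_t=c_t^j\Phi_tx_t^j$ satisfies $P_tf_t=f_{t-1}$. So the harmonic extensions of the $f_t$ agree with each other and define $u_j$ on $M$. The last estimate follows from \eqref{rho}.
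\end{proof}

\subsection{The growth orders}
\begin{proof}[Proof of Theorem \ref{B}]
Take $\vartheta$ and $u_j$ from Proposition \ref{shadow}. By Proposition \ref{geom}, it remains to show $d_k(M)=d_k$.

\begin{claim}\label{avg}
For $S_l\le t\le S_{l+1}$ and $j\le K_l$, we have
\[\log\frac{\|u_j(t)\|}{\|u_j(S_l)\|}=\sum_{S_l<t'\le t}\alpha_{p_j(t')}(h_{t'})+o(t)=d_j^l(t-S_l)+o(t)\]
as $t\to\infty$, uniformly in $j$.
\end{claim}

The first equality follows from Proposition \ref{shadow}. In a stage $i$ which corresponds to $\pi_s$, we have $h_{t'}=h^l$ and $p_j(t')=\pi_s(j)$ except for $O(i^{16})$ values of $t'$. The lengths of the $q_l\lesssim1$ stages of one repetition differ by $\lesssim i^{16}$. By Lemma \ref{word}, the sum over a complete repetition is therefore $d_j^l$ times its length, up to $2/l$ times its length and an error $\lesssim i^{16}$. An incomplete repetition and the last stage of the epoch contribute $\lesssim i^{17}$. So, if $t$ is in stage $i$, the total error is at most $2t/l$ plus a term $\lesssim i^{17}$. Since $t\sim i^{18}/18$, we have Claim \ref{avg}.

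We first prove $d_k(M)\le d_k$, assuming $d_k<\infty$. We have $d_j^l\le d_j$, and $S_l$ grows at least geometrically. Hence Claim \ref{avg} gives $\log\|u_j(t)\|\le d_jt+o(t)$. Since $\|u_j(t)\|$ is monotone and $\log r=t+o(t)$, the mean value inequality \cite{LS} gives $u_j\in H^{d_j+\epsilon}(M)$ for all $\epsilon>0$. The functions $u_1,\dots,u_k$ are nonzero and almost orthogonal on large spheres, and they have mean zero. So $1,u_1,\dots,u_k$ are independent, and $d_k(M)\le d_k$.

Next, suppose that $d_k(M)<d<d'<d_k$. Take a $k$-dimensional space $V\subset H^d(M)$ of functions vanishing at $o$. By the maximum principle and unique continuation, $\|u(0)\|$ is a norm on $V$. So
\begin{equation}\label{up}
\|u(t)\|\le e^{dt+o(t)}\|u(0)\|\qquad\text{uniformly for }u\in V.
\end{equation}
Fix a large $l$ and put $K=K_l$. The first $K$ coordinates of the vectors $x_{S_l}^j$ $(j\le K)$ form a matrix close to the identity, by \eqref{etab} and $K\lesssim1$. Hence every $u\in V$ can be written uniquely as
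\[u=\sum_{j=1}^K\beta_ju_j+w,\]
where the first $K$ coordinates of $\Phi_{S_l}^{-1}w(S_l)$ vanish. We choose $u\ne0$ with $\beta_1=\cdots=\beta_{k-1}=0$. Write $\xi_t=\Phi_t^{-1}w(t)=y_t+z_t$, where $y_t$ consists of the first $K$ coordinates.

\begin{claim}\label{high}
For $S_l<t\le S_{l+1}$, we have
\[|y_t|\le\eta_t^-|z_t|,\qquad|z_t|\ge e^{\alpha_{K+1}(h_t)-\varepsilon_t}|z_{t-1}|.\]
\end{claim}

From $\xi_{t-1}=Q_t\xi_t$ and \eqref{Q}, we get
\[\mu_K|y_t|\le|y_{t-1}|+\|E_t\||\xi_t|,\qquad|z_{t-1}|\le\mu_{K+1}|z_t|+\|E_t\||\xi_t|.\]
Assume $|y_{t-1}|\le\eta^-_{t-1}|z_{t-1}|$, which is true for $t-1=S_l$. Then \eqref{gap} gives
\[|y_t|\le(1-\gamma_t)\eta_{t-1}^-|z_t|+\tfrac12\varepsilon_t|\xi_t|.\]
In particular $|\xi_t|\le2|z_t|$. Substituting this in the inequalities above proves Claim \ref{high} by induction.

We have $\alpha_{K+1}\ge\alpha_{p_k(t)}$, $d_j^l\ge d_k^l$ for $j\ge k$, $d_k^l\to d_k$ and $S_l/S_{l+1}\to0$. So for large $l$, Claims \ref{avg} and \ref{high} show that the norm of each summand $\beta_ju_j$ $(j\ge k)$ and of $w$ increases from $S_l$ to $S_{l+1}$ by a factor at least $e^{d'S_{l+1}}$. At both times, the normalized nonzero summands have mutual inner products $O(i^{-3})$, where $i$ is the current stage, and there are at most $K+1\lesssim1$ of them. Therefore
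\[\|u(S_{l+1})\|\ge\tfrac12e^{d'S_{l+1}}\|u(S_l)\|\ge\tfrac12e^{d'S_{l+1}}\|u(0)\|.\]
For large $l$, this contradicts \eqref{up}.
\end{proof}

\section{Weyl type asymptotic formulas}
Recall that $m=n-1$ and $c_v=2v/m!$. The right hand side of \eqref{asym} is $(m/n)c_v^{-1/m}$.

\begin{proof}[Proof of Theorem \ref{D}]
By (F5), we have $k^{-n/m}\sum_{j\le k}\alpha_j(X)\to(m/n)c_v^{-1/m}$ for each $X\in\mathcal M_M$. Theorem \ref{A} and Fatou's lemma give
\begin{equation}\label{fatou}
\liminf_{k\to\infty}k^{-n/m}\sum_{j=1}^kd_j(M)\ge\frac mnc_v^{-1/m}
\end{equation}
for every $M$ with $v(M)=v$. So \eqref{asym} is necessary.

Conversely, assume \eqref{asym}. For $j,k>J$, put
\[\Delta_k=\max\Big\{0,\sum_{J<j\le k}(\bar\alpha_j-d_j)\Big\},\qquad f_j=2\max_{J<k\le2j}\frac{\Delta_k}{k-J}.\]
Then $\Delta_k=o(k^{n/m})$, and $f_j$ is nondecreasing and $o(j^{1/m})$. Since $d_j\ge j^{-1}\sum_{l\le j}d_l$, we get $f_j=o(d_j)$. At least half of the indices $J<j\le k$ satisfy $2j\ge k$, so $\sum_{J<j\le k}f_j\ge\Delta_k$. Hence Theorem \ref{B} applies to the sequence which equals $\bar\alpha_j$ for $j\le J$ and $d_j+f_j$ for $j>J$.
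\end{proof}

\begin{proof}[Proof of Corollary \ref{E}]
We may assume $\dim H^d(M)\to\infty$. If $\dim H^d(M)=k+1$, then \eqref{fatou} gives
\[d\ge\frac1k\sum_{j=1}^kd_j(M)\ge(1-o(1))\frac mn\Big(\frac k{c_v}\Big)^{1/m}.\]
This is the first inequality. If the second were false, there would be $c>c_v$ with $d_j(M)\le((j+1)/c)^{1/m}$ for all large $j$, contrary to \eqref{fatou}.

Equality in the second inequality is obtained from Theorem \ref{B} with $d_j=\bar\alpha_j$. For the first, take integers $J=k_0<k_1<\cdots$ with $k_{l-1}/k_l\to0$. For $k_{l-1}<j\le k_l$, let $d_j$ be the mean of $\bar\alpha_{k_{l-1}+1},\dots,\bar\alpha_{k_l}$, and put $d_j=\bar\alpha_j$ for $j\le J$. This sequence satisfies the assumptions of Theorem \ref{B}. The resulting manifold has $\dim H^d(M)>k_l$ for $d=d_{k_l}+1\sim(m/n)(k_l/c_v)^{1/m}$.
\end{proof}

Since $\dim H^d(M)$ is monotone in $d$, the limits in Corollary \ref{E} do not change if $d$ is restricted to integers. Together with $\dim H^d(\R^n)\sim2d^m/m!$, this gives the statement on Yau's inequality in the introduction.

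\begin{remark}\label{thr}
Corollary \ref{C} does not extend to all $v<1$. By \cite[Theorem 4.3]{Xu}, $M$ has a nonconstant harmonic function with polynomial growth if some $d>\min_X\alpha_1(X)$ differs from all $\alpha_j(X)$, $X\in\mathcal M_M$. If $v(M)$ is close to $1$, then all $X$ are close to $\Sp^m$, and $d=3/2$ has this property.

For $n=3$, the condition $v(M)>7/9$ is enough. Indeed, $X$ is then an Alexandrov surface of curvature at least $1$ by \cite{LyS}. It is a sphere, because its area exceeds $2\pi$. By \cite{LWX}, it is a limit of smooth spheres of curvature at least $1$, and $\lambda_1,\lambda_2\ge2$, $\lambda_4\ge6$. Hersch's inequality $\sum_{j=1}^3\lambda_j^{-1}\ge3v(M)/2$ \cite{He} gives $\lambda_3\le(3v(M)/2-1)^{-1}<6$, so any $d$ slightly below $2$ works. Thus in dimension three the volume threshold for existence lies in $[1/2,7/9]$. We have not determined its value.
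\end{remark}

\section{Appendix: a proof of Lemma \ref{var}}
Let $\lambda$ be the eigenvalue of $V$, and put $L=L_h$. We write $\odot$ for the symmetrized tensor product. For $f,g\in V$, we have
\begin{equation}\label{stress}
\begin{split}
\mathrm{div}(df\odot dg)&=\tfrac12d\big(\langle df,dg\rangle-\lambda fg\big),\\
L(fg)&=2\lambda fg-2\langle df,dg\rangle.
\end{split}
\end{equation}

\textit{Proof of 1.} For $\zeta=\mathrm{Hess}\,\chi$, integration by parts and \eqref{stress} give
\[M_V(\zeta)(f,g)=-\int\psi fg\,\omega,\qquad\psi=\Big(\frac{m-2}{4m}L+\frac\lambda m\Big)L\chi.\]
Every smooth $\psi$ with mean zero arises in this way, and constant $\psi$ give the scalar forms. Let $-\psi$ converge to a Dirac measure. Since linear spaces of forms on $V$ are closed, we have 1.

\textit{Proof of 2.} By 1, it suffices to show that the forms $f(x)g(x)$ span all symmetric forms on $V_0$. Otherwise, for a basis $f_1,f_2$ of $V_0$, a nonzero quadratic form vanishes at $(f_1(x),f_2(x))$ for all $x$. Then a nonzero element of $V_0$ vanishes on an open set, contrary to unique continuation.

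\textit{Proof of 3.} Suppose that 3 is false. Let $\lambda'\ne\lambda$ be the eigenvalue of $V'$, and take orthonormal $f,g\in V'$. Then $M_{V'}(\zeta)(f,g)$ is a linear function of the trace-free part of $M_V(\zeta)$. Since $\dim V=2$, it equals $M_V(\zeta)(\phi,\psi)$ for some orthogonal $\phi,\psi\in V$. As $\zeta$ is arbitrary,
\begin{equation}\label{lock}
df\odot dg-d\phi\odot d\psi=\chi h
\end{equation}
for some function $\chi$. Taking the trace gives $m\chi=\langle df,dg\rangle-\langle d\phi,d\psi\rangle$, so $\chi$ has mean zero. Taking the divergence then gives $(m-2)\chi=\lambda'fg-\lambda\phi\psi$.

Let $m\ge3$. A symmetrized product of two covectors has at most one positive and at most one negative eigenvalue, so its second largest eigenvalue is $0$. Hence \eqref{lock} forces $\chi=0$. Thus $\lambda'fg=\lambda\phi\psi$, and $L(fg)=L(\phi\psi)$ by \eqref{stress}. The latter gives $fg=\phi\psi$. So $fg=0$, contrary to unique continuation.

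Let $m=2$. In any isothermal coordinate $z$, we have
\begin{equation}\label{two}
\lambda'fg=\lambda\phi\psi,\qquad f_zg_z=\phi_z\psi_z.
\end{equation}
In particular $\phi,\psi\ne0$. The functions $f$ and $g$ have a common zero. Otherwise $f+\sqrt{-1}g=Re^{\sqrt{-1}\theta}$ globally on $\Sp^2$ with $\mathrm{div}(R^2\nabla\theta)=0$, so $\theta$ would be constant.

Center $z$ at a common zero. The leading Taylor terms of $f,g,\phi,\psi$ are nonzero harmonic polynomials
\[\mathrm{Re}(Az^j),\quad\mathrm{Re}(Bz^l),\quad\mathrm{Re}(A'z^{j'}),\quad\mathrm{Re}(B'z^{l'})\]
with $j,l\ge1$. The first equation in \eqref{two} gives $j+l=j'+l'$. Since $f_zg_z$ vanishes to order exactly $j+l-2$, the second gives $j',l'\ge1$ and $jlAB=j'l'A'B'$. The leading terms of the first equation now give
\[\lambda'AB=\lambda A'B',\qquad\lambda'\,\mathrm{Re}(A\bar Bz^j\bar z^l)=\lambda\,\mathrm{Re}(A'\bar B'z^{j'}\bar z^{l'}).\]
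The last identity implies $|j-l|=|j'-l'|$, and so $jl=j'l'$. Hence $\lambda=\lambda'$, a contradiction. \qed

\end{document}
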